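# A random walk proof of the Naber–Valtorta stratification theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Naber and Valtorta proved that the singular strata of a stationary approximate harmonic map are rectifiable and that its quantitative strata satisfy sharp volume bounds. We give a short, self-contained proof. It uses no Reifenberg-type theorem, no β-numbers of measures, no inductive covering and no ε-regularity. The volume bound comes from an explicit Gaussian random walk that ends within distance $r$ of any given point of the $k$-th quantitative stratum with probability at least $cr^k$. Rectifiability follows by applying the resulting packing bound after a linear change of variables.

## 1. Introduction

### 1.1 The theorem

Let $N\subset\mathbb R^n$ be a compact manifold, and write $B_r=B_r(0)\subset\mathbb R^m$ and $\partial_e u(z)=\nabla u(z)\,e$. We consider $u\in H^1(B_3,N)$ and $f\in L^2(B_3,\mathbb R^n)$ such that

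$$\int \Big(|\nabla u|^2\operatorname{div}X-2\sum_{i,j}\langle\partial_iu,\partial_ju\rangle\,\partial_iX^j\Big)=2\int\langle f,\partial_Xu\rangle\qquad\text{for all }X\in C_c^\infty(B_3,\mathbb R^m), \tag{S}$$

$$r^{4-m}\int_{B_r(x)}|f|^2\le \mathcal F r^\gamma\qquad\text{for all }B_r(x)\subset B_3, \tag{F}$$

where $\mathcal F,\gamma>0$. By Hölder's inequality, (F) holds if $f\in L^2\cap L^p$ with $p>m/2$. The approximate harmonic maps of [NV2] satisfy (S) and (F). They also satisfy $\Delta u+A(u)(\nabla u,\nabla u)=f$, which we will not need.

A map $h\in H^1_{\rm loc}(\mathbb R^m,N)$ is *$k$-symmetric* if it is homogeneous of degree zero and invariant under translations along a $k$-dimensional subspace. A ball $B_s(x)$ is *$(k,\epsilon)$-symmetric* for $u$ if the mean of $|u(x+s\,\cdot)-h|^2$ over $B_1$ is at most $\epsilon$ for some such $h$. A *tangent map* at $x$ is an $L^2_{\rm loc}$ limit of maps $u(x+s_i\,\cdot)$ with $s_i\to0$. Put

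$$\mathcal S^k_{\epsilon,r}=\{x\in B_3:\ \text{no ball }B_s(x)\subset B_3\text{ with }r\le s<1\text{ is }(k+1,\epsilon)\text{-symmetric}\},$$

$$\mathcal S^k_\epsilon=\bigcap_{r>0}\mathcal S^k_{\epsilon,r},\qquad \mathcal S^k=\{x\in B_3:\ \text{no tangent map at }x\text{ is }(k+1)\text{-symmetric}\}.$$

The definitions give $\mathcal S^k_\epsilon\subset\mathcal S^k$. A set is *$k$-rectifiable* if countably many Lipschitz images of subsets of $\mathbb R^k$ cover it up to an $\mathcal H^k$-null set. The case $k=m$ is trivial, so we fix $0\le k\le m-1$.

**Theorem 1** (Naber–Valtorta). *Assume (S), (F) and $3^{2-m}\int_{B_3}|\nabla u|^2\le\Lambda$. For each $\epsilon>0$ there are $C_\epsilon,c_\epsilon>0$, depending only on $m,N,\Lambda,\mathcal F,\gamma,\epsilon$, such that the following hold.*

*(a) For $0<r\le1$,*
$$\operatorname{Vol}\big(B_r(\mathcal S^k_{\epsilon})\cap B_1\big)\le\operatorname{Vol}\big(B_r(\mathcal S^k_{\epsilon,r})\cap B_1\big)\le C_\epsilon r^{m-k}.$$

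*(b) The sets $\mathcal S^k_\epsilon$ and $\mathcal S^k$ are $k$-rectifiable.*

*(c) If the balls $B_{s_i}(x_i)$ are disjoint, with $s_i\le1$ and $x_i\in B_2\cap\mathcal S^k_{\epsilon,c_\epsilon s_i}$, then $\sum_i s_i^k\le C_\epsilon$.*

Parts (a) and (b) are Theorems 3.1 and 3.2 of [NV2], where the exponent $m-k$ is printed as $n-k$. A packing estimate like (c) is stated there without proof; see the remark in Section 5. Section 6 treats Riemannian domains, and so also gives Theorem 1.1 of [NV2].

### 1.2 Previous proofs

For minimizing harmonic maps, the Hausdorff dimension bound on the singular set is due to Schoen and Uhlenbeck [SU]. Simon [Si] proved its rectifiability for analytic targets. Cheeger and Naber [CN] proved the volume bound $C_\eta r^{m-k-\eta}$, for every $\eta>0$, for stationary harmonic maps. The sharp bound and the rectifiability of all strata are due to Naber and Valtorta [NV1], who simplified the proof and extended it to approximate harmonic maps in [NV2].

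The proof in [NV2] has four parts:

1. rigidity lemmas, based on ε-regularity, unique continuation and defect measures;
2. an estimate for the Jones β-numbers of an arbitrary measure;
3. the discrete and rectifiable Reifenberg theorems, quoted from [NV1];
4. two inductive covering lemmas, followed by an induction on the energy.

The Reifenberg theorems have been reproved and extended by Miśkiewicz [Mi] and by Edelen, Naber and Valtorta [ENV]; see also [Na]. These proofs construct approximating manifolds, compare best planes between scales, and control bi-Lipschitz constants. For rectifiability one can instead quote the theorem of Azzam and Tolsa [AT]. As far as I know, this scheme remains the simplest available, and it is still the one used in current work such as [HXZ].

### 1.3 What is new

We replace the scheme by two statements about arbitrary Sobolev maps, each with a direct proof. For $\Omega\subset\mathbb R^m$ open, $v\in H^1(\Omega,\mathbb R^n)$ and $B_r(x)\subset\Omega$, set

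$$E(x,r)=\int_{B_r(x)}\frac{|\partial_{z-x}v(z)|^2}{|z-x|^m}\,dz,\qquad Q_{x,r}(e)=r^{2-m}\int_{B_r(x)}|\partial_ev|^2 .$$

Let $\lambda(x,r)$ be the $(k+1)$-th smallest eigenvalue of the quadratic form $Q_{x,r}$. Thus $\lambda(x,r)\ge\delta$ exactly when $Q_{x,r}(e)\ge\delta|e|^2$ on some subspace of dimension $m-k$. These quantities are invariant under translation and dilation of the domain. We add a subscript when the map needs to be specified.

**Theorem 2** (packing). *There is $K=K(m)\ge3$ with the following property. Let $\delta>0$ and $A\ge1$. Let $x_i$ be points in a ball of radius $R$, with $B_{3R}(x_i)\subset\Omega$, and let $0<\rho_i\le R$. Suppose that*
$$E(x_i,3R)\le A\delta,\qquad \lambda(x_i,r)\ge\delta\quad\text{for }\rho_i\le r\le R,$$
*and that the balls $B_{K\sqrt A\rho_i}(x_i)$ are disjoint. Then $\sum_i\rho_i^k\le e^{KA}R^k$.*

**Theorem 3** (rectifiability). *The set of $x\in\Omega$ such that $E(x,r)<\infty$ for some $r>0$ and $\liminf_{r\to0}\lambda(x,r)>0$ is $k$-rectifiable.*

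The constant $A$ need not be small, which removes the covering lemmas and the induction on energy. Planes at different scales are never glued together or compared, which removes the Reifenberg construction. On a Euclidean domain, the only tools beyond calculus and basic measure theory are Rellich's theorem and the $5r$-covering lemma.

The new steps are the random walk of Section 2 and the stretching argument of Section 4. The telescoping likelihood ratio in Section 2 is a device from sequential prediction [AW, Vo], and the observation scheme was suggested by stochastic localization [El]. Lemma 5 is a pointwise form of the $L^2$ subspace approximation of [NV1, NV2]. The two lemmas of Section 5 are versions of standard facts [Mo, CN, NV2]. All of these are proved below.

In Sections 2–4, $C$ denotes constants depending only on $m$.

## 2. A random walk

Let $r_j=2^{-j/2}$, and let $\xi$ be a standard Gaussian vector in $\mathbb R^m$.

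**Proposition 4.** *For each $j\ge1$, let $y\mapsto V_j(y)$ be a Borel map from $\mathbb R^m$ to a finite set of affine $k$-planes. There is a probability measure $\nu$ on $\mathbb R^m$ with the following property. If $|x|\le1$, $J\ge0$, $A\ge1$ and*
$$\sum_{j=1}^J r_j^{-2}\,\mathbb E\operatorname{dist}\big(x,V_j(x+r_{j-1}\xi)\big)^2\le A, \tag{1}$$
*then $\nu\big(B_{C\sqrt A\,r_J}(x)\big)\ge e^{-CA}r_J^k$.*

The idea is to keep a running estimate $a_j$ of a point $x$ from noisy observations $y_j=x+r_j\xi_j$. The walk generates its own observations without knowing $x$. It imitates the true ones at a cost of a factor $2^{-k/2}$ per step, up to a total error controlled by (1).

*Proof.* **Step 1: the walk.** Let $\Pi_0$ be the orthogonal projection onto a fixed $k$-plane through $0$. Given points $y_0,y_1,\dots$, let $\Pi_j$, for $j\ge1$, be the nearest-point projection onto $V_j(y_{j-1})$. Define

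$$a_0=0,\qquad a_{j+1}=\Pi_j\Big(\frac{a_j+y_j}2\Big),\qquad h_j=a_j-\Pi_ja_j,$$

$$q_j(y)=2^{-k/2}(2\pi r_j^2)^{-m/2}\exp\Big(-\frac{|\Pi_jy-a_j|^2}{4r_j^2}-\frac{|y-\Pi_jy|^2}{2r_j^2}\Big).$$

The objects $\Pi_j,a_j,h_j,q_j$ depend only on $y_0,\dots,y_{j-1}$. Since $|\Pi_jy-a_j|^2=|\Pi_jy-\Pi_ja_j|^2+|h_j|^2$, the function $q_j$ equals $e^{-|h_j|^2/(4r_j^2)}$ times a Gaussian probability density. This Gaussian has mean $\Pi_ja_j$, variance $2r_j^2$ in each direction along the plane, and variance $r_j^2$ in each normal direction.

At step $j=0,1,\dots$, the walk draws $y_j$ from this Gaussian with probability $e^{-|h_j|^2/(4r_j^2)}$. Otherwise it stops forever, and we put $a_i=a_j$ for all $i>j$. So the probability that it completes $J$ steps with $(y_0,\dots,y_{J-1})$ in a set $Y$ is $\int_Y\prod_{j<J}q_j(y_j)$.

If step $j$ is taken, then $a_{j+1}-a_j=-h_j+\frac12(\Pi_jy_j-\Pi_ja_j)$, and the two terms are orthogonal. Hence, as long as the walk has not stopped,

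$$\mathbb E\big[\,|a_{j+1}-a_j|^2\mid\text{the past}\,\big]=e^{-|h_j|^2/(4r_j^2)}\Big(|h_j|^2+\frac k2r_j^2\Big)\le Cr_j^2 .$$

The $r_j$ decay geometrically, so $a_\infty=\lim a_j$ exists almost surely. By Markov's inequality,

$$\mathbb P\big(|a_\infty-a_J|\le Cr_J\mid\text{the first }J\text{ steps}\big)\ge\tfrac12. \tag{2}$$

Let $\nu$ be the law of $a_\infty$. It does not depend on $x$, $J$ or $A$.

**Step 2: a telescoping identity.** Let $\Pi$ be the projection onto an affine plane, and let $x,y,a\in\mathbb R^m$. Put $a'=\Pi(\frac{a+y}2)$, $d=x-\Pi x$ and $h=a-\Pi a$. Then

$$\tfrac14|\Pi y-a|^2+\tfrac12|y-\Pi y|^2+|x-a'|^2+|d-\tfrac12h|^2=\tfrac12|y-x|^2+\tfrac12|x-a|^2+2|d|^2+d\cdot(y-x). \tag{3}$$

Indeed, for the components along the plane this is the parallelogram law. For the normal components, both sides equal $\frac12|y-\Pi y|^2+\frac12|h|^2+2|d|^2-d\cdot h$.

Now fix $x,J,A$ satisfying (1), and write

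$$g_j(y)=(2\pi r_j^2)^{-m/2}e^{-|y-x|^2/(2r_j^2)},\qquad \xi_j=\frac{y_j-x}{r_j},\qquad d_j=\frac{x-\Pi_jx}{r_j}.$$

Drop the term $|d-\frac12h|^2$ in (3) and divide by $r_j^2=2r_{j+1}^2$. This gives

$$\log\frac{q_j(y_j)}{g_j(y_j)}\ge-\frac k2\log2+\frac{|x-a_{j+1}|^2}{2r_{j+1}^2}-\frac{|x-a_j|^2}{2r_j^2}-2|d_j|^2-d_j\cdot\xi_j .$$

Summing over $j<J$ and using $|x-a_0|\le1$, we obtain, for all $y_0,\dots,y_{J-1}$,

$$\prod_{j<J}q_j(y_j)\ \ge\ r_J^k\,e^{-1/2-T}\prod_{j<J}g_j(y_j),\qquad T=\sum_{j<J}\big(2|d_j|^2+d_j\cdot\xi_j\big). \tag{4}$$

**Step 3: change of measure.** Let $\mathbb P_x$ be the law with density $\prod_{j<J}g_j(y_j)$. Under $\mathbb P_x$ the $\xi_j$ are independent standard Gaussians. The vector $d_0$ is constant with $|d_0|\le1$, and for $j\ge1$ the vector $d_j$ is a function of $\xi_{j-1}$. By (1),

$$\sum_{j<J}\mathbb E_x|d_j|^2\le 1+A\le2A .$$

The variables $d_j\cdot\xi_j$ are orthogonal in $L^2(\mathbb P_x)$, and $\mathbb E_x(d_j\cdot\xi_j)^2=\mathbb E_x|d_j|^2$. Therefore $\mathbb E_x|T|\le4A+\sqrt{2A}\le6A$.

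Since $\Pi_j$ is 1-Lipschitz,
$$|x-a_{j+1}|\le r_j|d_j|+\tfrac12|x-a_j|+\tfrac12r_j|\xi_j|.$$
So the numbers $b_j=\mathbb E_x|x-a_j|/r_j$ satisfy $b_0\le1$ and $b_{j+1}\le b_j/\sqrt2+2\sqrt A+\sqrt{m/2}$ for $j<J$. Hence $b_J\le C\sqrt A$.

By Markov's inequality, the set
$$Y=\{T\le24A\ \text{ and }\ |x-a_J|\le C\sqrt A\,r_J\}$$
has $\mathbb P_x(Y)\ge\frac12$ for a suitable $C$. Integrate (4) over $Y$. It follows that the walk of Step 1 satisfies $|x-a_J|\le C\sqrt A\,r_J$ with probability at least $\frac12e^{-1/2-24A}r_J^k$. Together with (2), this proves the proposition. ∎

## 3. Proof of Theorem 2

**Lemma 5.** *If $\lambda(p,r)\ge\delta>0$, there is an affine $k$-plane $V(p,r)$ such that*
$$\delta\operatorname{dist}(x,V(p,r))^2\le r^{2-m}\int_{B_r(p)}|\partial_{z-x}v(z)|^2\,dz\qquad\text{for every }x\in\mathbb R^m .$$

*Proof.* The right side is a nonnegative quadratic polynomial in $x$ with quadratic part $Q_{p,r}$. It therefore attains its minimum at some point $x_*$, and it is at least $Q_{p,r}(x-x_*)$. Take the plane through $x_*$ spanned by eigenvectors for the $k$ smallest eigenvalues of $Q_{p,r}$. ∎

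*Proof of Theorem 2.* We may assume that there are finitely many points, that $R=1$, and that all $x_i\in B_1$.

For $j\ge1$ let $X_j=\{x_i:\rho_i\le r_j\}$. Define $V_j(y)=V(p,r_j)$, where $p$ is the point of $X_j$ nearest to $y$, with ties broken by the least index. If $X_j$ is empty, use any fixed plane. Let $\nu$ be the measure given by Proposition 4.

Fix $x=x_i$, and choose $J\ge0$ with $\rho_i\le r_J<\sqrt2\rho_i$. For $1\le j\le J$ we have $x\in X_j$. So the point $p\in X_j$ nearest to $y=x+r_{j-1}\xi$ satisfies $|p-x|\le2|y-x|\le3r_j|\xi|$. With $t=1+3|\xi|$, this gives $B_{r_j}(p)\subset B_3(x)\cap B_{tr_j}(x)$. Lemma 5 and summation of a geometric series yield

$$\delta\sum_{j=1}^Jr_j^{-2}\operatorname{dist}\big(x,V_j(x+r_{j-1}\xi)\big)^2\le\int_{B_3(x)}|\partial_{z-x}v|^2\sum_{j:\ r_j>|z-x|/t}r_j^{-m}\,dz\le Ct^mE(x,3).$$

Since $\mathbb E\,t^m\le C$, condition (1) holds with $CA$ in place of $A$. For a suitable $K(m)\ge3$ we conclude that

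$$\nu\big(B_{K\sqrt A\rho_i}(x_i)\big)\ge e^{-KA}\rho_i^k\qquad\text{for every }i.$$

These balls are disjoint and $\nu$ has mass one. Summing over $i$ finishes the proof. ∎

## 4. Proof of Theorem 3

We stretch space in the directions normal to an approximating plane. The stretched set obeys the same packing bound, but its steep parts have become much larger. They must therefore have had small measure to begin with. Throughout, $\mathcal H^k$ is regarded as an outer measure.

Let $\kappa\ge4$ be a constant, to be fixed at the end in terms of $m$. **The constants $C$ do not depend on $\kappa$.**

If $E(x,r)$ is finite for some $r$, then it tends to $0$ as $r\to0$. So the set in Theorem 3 is a countable union of bounded sets $F$, for each of which there are $\delta,R_0>0$ such that every $x\in F$ satisfies

$$B_{6R_0}(x)\subset\Omega,\qquad E(x,6R_0)\le\kappa^{-2m}\delta,\qquad\lambda(x,r)\ge\delta\quad\text{for }0<r\le R_0. \tag{5}$$

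It suffices to show that such a set $F$ is rectifiable.

**Step 1: measure bound and flatness.** Let $\rho\le r\le R_0$ and $y\in\mathbb R^m$. By Theorem 2 with $A=1$, a $2K\rho$-separated subset of $F\cap B_r(y)$ has at most $C(r/\rho)^k$ points. Letting $\rho\to0$ gives

$$\mathcal H^k(F\cap B_r(y))\le Cr^k. \tag{6}$$

In particular $\mathcal H^k(F)<\infty$. This settles the case $k=0$, so assume $k\ge1$, and hence $m\ge2$.

Let $x,z\in F$ with $|z-x|\le r\le R_0$. Since $B_r(x)\subset B_{2r}(z)$, Lemma 5 gives

$$\operatorname{dist}(z,V(x,r))^2\le\delta^{-1}2^mr^2E(z,2r)\le2^m\kappa^{-2m}r^2\le\Big(\frac r{2\kappa}\Big)^2 .$$

This applies also to $z=x$. So the linear subspace $W(x,r)$ parallel to $V(x,r)$ satisfies

$$\operatorname{dist}(z-x,W(x,r))\le r/\kappa\qquad\text{for all }z\in F\text{ with }|z-x|\le r. \tag{7}$$

**Step 2: stretching.** Fix $p\in F$ and $R\le R_0$, and put $G=F\cap B_R(p)$. Let $P$ and $P^\perp$ be the orthogonal projections onto $W(p,R)$ and its complement. Set

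$$L=P+\kappa P^\perp,\qquad\tilde v=v\circ L^{-1}.$$

By (7), $L(G)\subset B_{2R}(Lp)$. We have $|e|\le|Le|\le\kappa|e|$, $1\le\det L\le\kappa^m$ and $\partial_{Le}\tilde v(Lz)=\partial_ev(z)$. For $x\in G$ and $r\le2R$, a change of variables therefore gives

$$E_{\tilde v}(Lx,6R)\le\kappa^mE_v(x,6R)\le\kappa^{-m}\delta,\qquad Q^{\tilde v}_{Lx,r}(Le)\ge\kappa^{2-m}Q^v_{x,r/\kappa}(e).$$

The second inequality and (5) imply $\lambda_{\tilde v}(Lx,r)\ge\kappa^{-m}\delta$. So Theorem 2 applies to $\tilde v$, with $\kappa^{-m}\delta$ in place of $\delta$, with $2R$ in place of $R$, and again with $A=1$. Taking $\rho_i=s_i/(5K)$, we obtain

$$\sum_is_i^k\le CR^k\quad\text{whenever }x_i\in G,\ s_i\le R,\text{ and the balls }B_{s_i/5}(Lx_i)\text{ are disjoint.} \tag{8}$$

**Step 3: steep points have small measure.** Call $x\in G$ *steep* if there are points $x'\in G\setminus\{x\}$ arbitrarily close to $x$ with $|P^\perp(x'-x)|\ge\frac12|x'-x|$.

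If $x$ is not steep, there is an integer $l$ such that $|P^\perp(x'-x)|\le|P(x'-x)|$ for all $x'\in G\cap B_{1/l}(x)$. Any set of such points with the same $l$ and diameter less than $1/l$ is the graph of a 1-Lipschitz map on a subset of $W(p,R)$. So countably many Lipschitz graphs cover the points that are not steep. This is the usual cone criterion [Ma, Chapter 15].

Let $x$ be steep, and choose $x'$ as above with $s=s(x):=|x'-x|\le R$. We claim that

$$\mathcal H^k(Z_x)\le Cs^k/\kappa,\qquad\text{where }Z_x=\{z\in G:|Lz-Lx|<s\}. \tag{9}$$

Let $e$ be the unit vector in the direction of $P^\perp(x'-x)$, and let $P'$ be the orthogonal projection onto $W(x,s)$. By (7),
$$e\cdot P'(x'-x)\ge s/2-s/\kappa\ge s/4 .$$
Thus the functional $w\mapsto e\cdot w$ on $W(x,s)$ has norm at least $\frac14$, and its kernel $U$ has dimension $k-1$.

If $z\in Z_x$, then $|z-x|<s$ and $|e\cdot(z-x)|\le s/\kappa$. By (7), $|e\cdot P'(z-x)|\le2s/\kappa$. Hence $P'(z-x)$ is within $8s/\kappa$ of $U$, and $z-x$ is within $9s/\kappa$ of $U$. So $Z_x$ is covered by $C\kappa^{k-1}$ balls of radius $s/\kappa$, and (6) gives (9).

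By the $5r$-covering lemma, there are countably many steep points $x_i$ such that the balls $B_{s(x_i)/5}(Lx_i)$ are disjoint and the sets $Z_{x_i}$ cover all steep points. By (8) and (9), the steep points have measure at most $CR^k/\kappa$. We have shown:

$$F\cap B_R(p)\text{ is covered by countably many Lipschitz graphs and a set of measure at most }CR^k/\kappa. \tag{10}$$

**Step 4: conclusion.** Let $\sigma<\infty$ be the infimum of $\mathcal H^k(F\setminus\Gamma)$ over all countable unions $\Gamma$ of $k$-dimensional Lipschitz graphs. It is attained by the union $\Gamma$ of a minimizing sequence.

Suppose $\sigma>0$. By the definition of Hausdorff measure, $F\setminus\Gamma$ can be covered by balls $B_{R_i}(p_i)$ with $p_i\in F$, $R_i\le R_0$ and $\sum R_i^k\le C\sigma$. Apply (10) in each ball and add the resulting graphs to $\Gamma$. This gives $\sigma\le C\sigma/\kappa$, a contradiction once $\kappa=\kappa(m)$ is large. Hence $\sigma=0$. ∎

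## 5. Proof of Theorem 1

Write $\theta(x,r)=r^{2-m}\int_{B_r(x)}|\nabla u|^2$, and use the same notation for other maps. The equation (S) enters only through the following monotonicity estimate.

**Lemma 6.** *Assume (S) and (F). If $B_R(x)\subset B_3$ and $0<r\le R\le1$, then*
$$\theta(x,r)+E(x,r)\le C(\mathcal F,\gamma)\,\big(1+\theta(x,R)\big).$$

*Proof.* Test (S) with $X(z)=\phi(|z-x|)(z-x)$ and let $\phi$ tend to the indicator function of $[0,r]$. The function $\theta=\theta(x,\cdot)$ is locally absolutely continuous, and for almost every $r$ we get

$$\theta'(r)=2r^{-m}\int_{\partial B_r(x)}|\partial_{z-x}u|^2-2r^{1-m}\int_{B_r(x)}\langle f,\partial_{z-x}u\rangle. \tag{11}$$

By Cauchy–Schwarz and (F), the last term has absolute value at most
$$2\sqrt{\mathcal F}\,r^{\gamma/2-1}\sqrt\theta\le\sqrt{\mathcal F}\,r^{\gamma/2-1}(1+\theta).$$
With $\omega(r)=\exp(2\sqrt{\mathcal F}\,r^{\gamma/2}/\gamma)\ge1$, it follows that
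$$\big(\omega\,(1+\theta)\big)'\ge2r^{-m}\int_{\partial B_r(x)}|\partial_{z-x}u|^2 .$$
Integrating shows that $\theta(x,r)$ and $2E(x,R)$ are both at most $\omega(1)(1+\theta(x,R))$. ∎

**Lemma 7.** *Let $v\in H^1(B_R(x),N)$ satisfy $\theta(x,r)+E(x,r)\le\Lambda_1$ for all $r\le R$.*

*(i) There is $\delta=\delta(m,N,\Lambda_1,\epsilon)\in(0,1)$ such that, if $r\le R$ and $\lambda(x,r)<\delta$, then $B_s(x)$ is $(k+1,\epsilon)$-symmetric for some $s\in[\delta r,r)$.*

*(ii) If $\liminf_{r\to0}\lambda(x,r)=0$, then some tangent map at $x$ is $(k+1)$-symmetric.*

*Proof.* We begin with a compactness observation. Suppose that $v_i$ is bounded in $H^1(B_1,N)$, that $\int_{B_1}|\partial_zv_i(z)|^2dz\to0$, and that $\lambda_{v_i}(0,1)\to0$. Along a subsequence, $v_i$ converges weakly in $H^1$ and, by Rellich's theorem, strongly in $L^2$ to an $N$-valued map $h$. We may also assume that orthonormal eigenvectors for the $k+1$ smallest eigenvalues converge. Then $\partial_zh(z)=0$, and $\partial_eh=0$ for $k+1$ orthonormal vectors $e$. So the homogeneous extension of $h$ is $(k+1)$-symmetric.

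(i) Put
$$D(s)=s^{-m}\int_{B_s(x)}|\partial_{z-x}v|^2 .$$
By the observation and scaling, there is $\eta=\eta(m,N,\Lambda_1,\epsilon)\in(0,1)$ such that $B_s(x)$ is $(k+1,\epsilon)$-symmetric whenever $D(s)\le\eta$ and $\lambda(x,s)\le\eta$. Let $\tau=e^{-\Lambda_1/\eta}$ and $\delta=\eta\tau^m$.

By Fubini's theorem, $\int_0^rD(s)\,ds/s\le E(x,r)\le\Lambda_1$. Hence $D(s)\le\eta$ for some $s\in(\tau r,r)$. For this $s$,
$$\lambda(x,s)\le(r/s)^{m-2}\lambda(x,r)\le\tau^{-m}\delta=\eta .$$

(ii) Take $s_i\to0$ with $\lambda(x,s_i)\to0$, and put $v_i=v(x+s_i\,\cdot)$. For each $t>0$, these maps are bounded in $H^1(B_t)$ for large $i$, and
$$\int_{B_t}|\partial_zv_i|^2\le t^mE(x,ts_i)\to0 .$$
So a subsequence converges to a homogeneous tangent map. By the observation, that map is $(k+1)$-symmetric. ∎

*Proof of Theorem 1.* **(b)** By Lemma 6 and Lemma 7(ii), $\mathcal S^k$ is contained in the set of Theorem 3 for $v=u$. So $\mathcal S^k$ and its subset $\mathcal S^k_\epsilon$ are $k$-rectifiable.

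**(c)** For $x\in B_2$ we have $\theta(x,1)\le3^{m-2}\Lambda$. Lemma 6 then gives $\theta(x,r)+E(x,r)\le\Lambda_1(m,\Lambda,\mathcal F,\gamma)$ for all $r\le1$. Take $\delta$ from Lemma 7(i), and set

$$A=\max\{1,\Lambda_1/\delta\},\qquad c_\epsilon=\frac{\delta}{K\sqrt A},\qquad\rho_i=\frac{s_i}{K\sqrt A}\le\frac13 .$$

Then $x_i\in\mathcal S^k_{\epsilon,\delta\rho_i}$, so Lemma 7(i) gives $\lambda(x_i,r)\ge\delta$ for $\rho_i\le r\le1$. Also $E(x_i,1)\le A\delta$. Cover $B_2$ by $C(m)$ balls of radius $R=\frac13$ and apply Theorem 2 in each of them.

**(a)** For $r\ge c_\epsilon$ the bound is trivial after enlarging $C_\epsilon$. Otherwise put $s=r/c_\epsilon$. By (c), a maximal $2s$-separated subset of $\mathcal S^k_{\epsilon,r}\cap B_2$ has at most $C_\epsilon s^{-k}$ points. The balls of radius $3s$ about these points cover $B_r(\mathcal S^k_{\epsilon,r})\cap B_1$. This gives the bound, after enlarging $C_\epsilon$ again. ∎

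**Remark.** The packing statement in [NV2, Theorem 3.3] is printed with exponent $n$ and with $c_\epsilon=1$. With the exponent $k$, one cannot take $c_\epsilon=1$. For example, let $u(z)=z/|z|$ in $\mathbb R^3$ and $k=0$. The maps $u(b+\cdot)$ with $|b|\le2$ form a compact subset of $L^2(B_1)$. It is disjoint from the closed set of maps that are invariant in some direction. So for small $\epsilon$, every point $x_i=4^{-i}e_1$ lies in $\mathcal S^0_{\epsilon,s_i}$ with $s_i=|x_i|/2$. Yet the infinitely many balls $B_{s_i}(x_i)$ are disjoint.

## 6. Riemannian domains

Let $u$ now be defined on a ball $B_3(p)$ of a smooth Riemannian manifold $(M,g)$, with $|\sec|\le K_M$ and $\operatorname{inj}\ge K_M^{-1}$ on $B_2(p)$. Conditions (S) and (F) are read with respect to $g$. Symmetry and tangent maps at $x$ are those of $u_x=u\circ\exp_x$ at the origin of $T_xM$. We show that (a) and (b) still hold, with $C_\epsilon$ depending also on $K_M$. Since Theorems 2 and 3 involve no equation, it is enough to check their hypotheses in a chart.

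For (a) we may assume that $r$ is small, so only points $x\in B_{3/2}(p)$ matter, and the constants $C,r_0$ below depend only on $m$ and $K_M$. For (b) we work near an arbitrary point of $B_3(p)$ and allow all constants to depend on that point.

**Monotonicity.** Let $t=\operatorname{dist}(x,\cdot)$. Hessian comparison gives $|\nabla(t\nabla t)-\mathrm{Id}|\le Ct^2$ for $t\le r_0$. Testing (S) with $\phi(t)\,t\nabla t$ therefore gives (11) with an extra term bounded by $Cr\theta$. This term is absorbed by multiplying $\omega$ by $e^{Cr^2}$. The map $\exp_x$ is uniformly bi-Lipschitz on $B_{r_0}$ and carries the position vector field to $t\nabla t$. Hence

$$\theta_{u_x}(0,r)+E_{u_x}(0,r)\le\Lambda_1(m,K_M,\Lambda,\mathcal F,\gamma)\qquad\text{for }r\le r_0,$$

and Lemma 7 applies to $u_x$ at the origin.

**Charts.** Cover $B_{3/2}(p)$ by a bounded number of balls of definite radius, whose doubles carry charts $\varphi$ in which $g_{ij}$, $g^{ij}$ and $\partial g_{ij}$ are bounded by $C$. Under the stated curvature and injectivity bounds, harmonic coordinates have these properties [JK]. For (b), any smooth chart will do.

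Put $v=u\circ\varphi^{-1}$ and $\psi=\varphi\circ\exp_x$, so that $u_x=v\circ\psi$. By the Jacobi equation, the differential of $\exp_x$ at $w$ differs from parallel transport by $O(|w|^2)$. In the chart, parallel transport is $\mathrm{Id}+O(|w|)$. So, after decreasing $r_0$, the map $\psi$ is uniformly bi-Lipschitz on $B_{r_0}$, and

$$|D\psi(w)-D\psi(0)|\le C|w|,\qquad|\psi(w)-\psi(0)-D\psi(w)w|\le C|w|^2 .$$

For $r\le r_0$, the chain rule now gives

$$E_v(\varphi(x),r/C)\le CE_{u_x}(0,r)+C\int_{B_r}|w|^{4-m}|\nabla u_x|^2\,dw\le C\Lambda_1,$$

$$\lambda_v(\varphi(x),r)\ge C^{-1}\lambda_{u_x}(0,r/C)-C\Lambda_1r^2 .$$

The integral in the first line is at most $C\Lambda_1r^2$, by summing the bound on $\theta_{u_x}$ over dyadic annuli.

By Lemma 7(ii), the image of $\mathcal S^k$ in the chart lies in the set of Theorem 3 for $v$. This proves (b).

If $x\in\mathcal S^k_{\epsilon,r}$, then Lemma 7(i) gives $\lambda_v(\varphi(x),s)\ge\delta/(2C)$ for $Cr/\delta\le s\le R$. Here $R>0$ depends only on $m,K_M,\Lambda_1,\delta$, and is chosen small enough that also $E_v(\varphi(x),3R)\le C\Lambda_1$. Applying Theorem 2 to a maximal separated set, as in Section 5, proves (a). ∎
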